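\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newcommand{\ms}{\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\d}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\bp}{\noindent {\it Proof}.\,\,}
\newcommand{\ep}{\hfill$\Box$ \vskip 0.08in}

\begin{document}

\title[Parabolic measure and rectifiability of graphs]{Parabolic measure and uniform rectifiability of graphs for Dahlberg--Kenig--Pipher operators}
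\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It was proved in \cite{BHMN} that the caloric measure of the domain above a Lip$(1,1/2)$ graph is $A_\infty$ only when the graph is parabolic uniformly rectifiable. This was extended in \cite{BFHH} to operators $L=\d_t-\dv A\nabla$ whose coefficients satisfy an $L^1$ Carleson condition. We settle the case of the $L^2$ Carleson condition of Dahlberg, Kenig, and Pipher.

We only assume that the mean oscillation of the real, possibly nonsymmetric, matrix $A$ on Whitney regions satisfies a quadratic Carleson condition, and we show that the parabolic measure of $L$ is $A_\infty$ if and only if the graph is parabolic uniformly rectifiable. The exponent $2$ is optimal. The result comes from an estimate that holds for all bounded measurable coefficients: up to the oscillation of $A$, the square sum of the $\beta$-numbers of the graph is comparable to the logarithmic integral of the Poisson kernel. The proof uses a logarithmic integration by parts similar to that of \cite{DFM}.

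\ms\noindent
{\sc R\'esum\'e.}
On consid\`ere un op\'erateur parabolique dont les coefficients v\'erifient une condition de Carleson quadratique, au-dessus d'un graphe Lip$(1,1/2)$. On montre que sa mesure parabolique est $A_\infty$ si et seulement si le graphe est uniform\'ement rectifiable au sens parabolique.
\end{abstract}

\maketitle

\ms\noindent{\bf Key words/Mots cl\'es.}
Parabolic uniform rectifiability, parabolic measure, Dahlberg--Kenig--Pipher operators, free boundary problems.

\tableofcontents

\section{Introduction}

The absolute continuity of harmonic measure is closely tied to the rectifiability of the boundary. Dahlberg \cite{Da} showed that the harmonic measure of a Lipschitz domain is an $A_\infty$ weight with respect to surface measure. In the opposite direction, Hofmann, Martell, and Uriarte-Tuero \cite{HMU} showed that in a uniform domain with Ahlfors regular boundary, the $A_\infty$ property forces the boundary to be uniformly rectifiable. Both statements survive when the Laplacian is replaced by $-\dv A\nabla$, provided that $|\nabla A|^2\delta\,dX$ is a Carleson measure, where $\delta$ is the distance to the boundary and $\delta|\nabla A|$ is bounded. This is the Dahlberg--Kenig--Pipher (DKP) condition. The direct result is due to Kenig and Pipher \cite{KP}. The converse came in two stages, first in \cite{HMT} under the stronger assumption that $|\nabla A|\,dX$ is a Carleson measure, and then in \cite{HMMTZ} under the DKP condition itself.

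In the parabolic setting the converse is already a serious question for graphs. The natural analogue of a Lipschitz domain is
\begin{equation}\label{defOmega}
\Omega=\{(y,x,t)\in\R\times\R^{n-1}\times\R\,;\ y>\psi(x,t)\},
\end{equation}
where $\psi$ is Lipschitz in $x$ and H\"older continuous of exponent $1/2$ in $t$. Kaufman and Wu \cite{KW} (see also \cite{LS}) found such domains whose caloric measure is singular. Lewis and Murray \cite{LM} recovered the $A_\infty$ property by asking in addition that $\psi$ have half a time derivative in BMO. Such graphs are called \emph{regular}, and they are exactly the Lip$(1,1/2)$ graphs that are parabolic uniformly rectifiable \cite{H,HLN}. The theorem of Lewis and Murray was extended to operators
\begin{equation}\label{defL}
L=\d_t-\dv A\nabla
\end{equation}
with DKP coefficients in \cite{HL,RN,DPP}. The necessity of the extra half derivative is much more recent. It was obtained by Bortz, Hofmann, Martell, and Nystr\"om for the heat equation, and by Bortz, Ferris, Hidalgo-Palencia, and Hofmann in the following form.

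\begin{theorem}[\cite{BHMN,BFHH}]\label{Known}
Let $\Omega$ and $L$ be as in \eqref{defOmega} and \eqref{defL}. Assume that $\delta|\nabla A|+\delta^2|\d_tA|$ is bounded, and that $|\nabla A|+\delta|\d_tA|$ is the density of a Carleson measure on $\Omega$. If the parabolic measures of both $L$ and $L^*$ are $A_\infty$, then the graph of $\psi$ is regular. When $A$ is symmetric, the assumption on $L^*$ can be dropped.
\end{theorem}

This is the counterpart of \cite{HMT}. The counterpart of \cite{HMMTZ}, with the quadratic condition on $|\nabla A|^2\delta+|\d_tA|^2\delta^3$, has to our knowledge remained open. There has been further progress for the heat equation and for singular integrals \cite{BHHW,Ho}, but Theorem \ref{Known} is the best result we know of for variable coefficients.

Each of the two available methods meets an obstacle. Integrating by parts the second derivatives of the Green function, as in \cite{HMT,BFHH}, leaves terms that are linear in $\nabla A$. The compactness argument of \cite{HMMTZ} avoids these terms, but it only gives qualitative information at most locations and scales. This is enough to imply uniform rectifiability in the elliptic case. It is not enough here, since a graph can be as flat as we like at every scale without being regular.

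Our main result removes these obstacles. The precise definitions are in Section \ref{SDef}.

\begin{theorem}\label{Main1}
Let $\Omega$ be the domain above a Lip$(1,1/2)$ graph, and let $L=\d_t-\dv A\nabla$, where $A$ is real, bounded, measurable, and elliptic. Assume that $A$ satisfies the weak DKP condition of Definition \ref{defDKP}. Then the following are equivalent:
\begin{enumerate}[(i)]
\item the parabolic measure of $L$ is $A_\infty$;
\item the graph of $\psi$ is regular;
\item the parabolic measure of $L^*$ is $A_\infty$.
\end{enumerate}
The constants in each condition depend only on those in any other one, and on $n$, the ellipticity of $A$, the Lip$(1,1/2)$ constant of $\psi$, and the weak DKP constant.
\end{theorem}

\noindent{\em Remarks:}
\begin{itemize}
\item The main point is that (i) implies (ii). It improves on Theorem \ref{Known} in three ways. The Carleson condition is quadratic, it only involves mean oscillations of $A$, and a single operator is enough even when $A$ is not symmetric.

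\item The implication from (ii) to (i) is known under pointwise versions of the DKP condition, as we recalled above. We prove it under the weak one, for which the elliptic result in a half-space is due to \cite{DLM,BTZ}.

\item Condition (i) is known to be equivalent to the solvability of the $L^p$ Dirichlet problem for some $p<\infty$; see \cite{Ny,HL}.

\item Theorem \ref{Main1} is a consequence of Theorem \ref{Main2}, which requires no Carleson condition at all and compares the $\beta$-numbers of $\psi$ with the logarithmic integral of the Poisson kernel. For harmonic measure, estimates of this flavor go back to \cite{BJ,Az}.

\item We only treat graphs, and make no claim about general parabolic Ahlfors regular boundaries.
\end{itemize}

Our proof shares some features with an argument of David, Feneuil, and Mayboroda \cite{DFM}. They bound the square of $\nabla\ln(G/D)$, where $G$ is a Green function and $D$ a smooth distance to the boundary, by integrating by parts against an explicit solution. The errors are Carleson measures, and the $A_\infty$ property is needed for just one term, the integral of the logarithm of the Poisson kernel. In \cite{DFM} the boundary is known to be uniformly rectifiable, and this is what makes $D$ an approximate solution. We have no such function. We apply a similar logarithmic computation to a smooth average $K$ of the Poisson kernel, which plays the role of $G/D$. In that form it is the parabolic version of an identity of Fefferman, Kenig, and Pipher \cite{FKP}. We then integrate $G$ by parts against explicit solutions of a frozen equation, chosen anew at each location and scale. This bounds a Littlewood--Paley piece of $\psi$ by $\nabla\ln K$, the oscillation of $A$, and the \emph{square} of a $\beta$-number. To absorb the square, qualitative flatness at most scales is enough, and we get it from a Liouville theorem.

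Linearizing near a plane by Fourier analysis is familiar from the study of Riesz transforms on graphs, for instance in \cite{To}. The Liouville theorem uses a Baiocchi transform and the comparison of time translates for the parabolic obstacle problem, as in \cite{CPS}.

Let us check that the exponent $2$ in the assumption on $A$ cannot be increased. Take $\eta>0$ small, and set
\[
g_j(t)=\eta\,j^{-1/2}2^{-j}\cos(4^jt),\qquad \psi(x,t)=\sum_{j\geq1}g_j(t).
\]
This is a Lip$(1,1/2)$ function. By Parseval's identity, the average over a period of the number $\beta(\cdot,r)^2$ of Definition \ref{defReg} is at least $c/\ln(1/r)$ for small $r$, so the graph is not regular. Let $\chi$ be smooth, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and put
\[
F(s,t)=\frac{s^2}2+s\sum_{j\geq1}\chi(2^js)g_j(t)\qquad\text{for } s>0.
\]
Then $F_s(0^+,t)=\psi$, and $|F_{ss}-1|+|F_t|\leq C\eta\,\ln(2+1/s)^{-1/2}\1_{s<1}$. Hence the relation $y=F_s(u,t)$ defines a function $u(y,t)$ on $\Omega$ that is comparable to $\delta=y-\psi$. Let $a=(1+F_t)F_{ss}$, evaluated at $(u,t)$, and $A=\mathrm{diag}(a,1,\dots,1)$. We have $au_y=1+F_t$ and $u_t=-F_{st}u_y$, so $u_t+(au_y)_y=0$, that is, $L^*u=0$. If $P$ lies at distance $R$ from the boundary, the maximum principle gives $G(P,\cdot)\leq CR^{-n-1}u$ outside of a Whitney neighborhood of $P$. By Lemma \ref{Standard}, the Poisson kernel is then bounded by $CR^{-n-1}$, and \eqref{polechange} shows that the parabolic measure is $A_\infty$. Yet $|A-I|\leq C\ln(2+1/\delta)^{-1/2}\1_{\delta<C}$, so the $p$-th power of the oscillation of $A$ satisfies the Carleson condition for every $p>2$.

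The next section contains the definitions, the classical estimates that we need, and the general form of our theorem. The proof occupies Section \ref{SProof}.

\ms
We write $f\lesssim g$ when $f\leq Cg$, and $f\approx g$ when $f\lesssim g\lesssim f$. Unless otherwise stated, $C$ depends only on $n$ and on the constants $M$ and $\Lambda$ below.

\section{Definitions and earlier results}\label{SDef}

Let $n\geq1$. We write the points of $\R^{n+1}$ as $Y=(y,z)$, with $z=(x,t)\in\E:=\R^{n-1}\times\R$. The operators $\nabla$ and $\dv$ act on the space variables $(y,x)$. We set $\|z\|=\max(|x|,|t|^{1/2})$, and denote by $Q(z,r)$ the ball of $\E$ for the corresponding distance, so that $|Q(z,r)|=cr^{n+1}$. An \emph{affine function} on $\E$ is always an affine function of $x$ alone.

We fix $M\geq1$ and a function $\psi$ with $|\psi(z)-\psi(z')|\leq M\|z-z'\|$. We let $\Omega$ be as in \eqref{defOmega}, and set $\delta(y,z)=y-\psi(z)$ and $\Psi(z)=(\psi(z),z)$. We need the boxes and the Whitney regions
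\begin{align*}
B(z,r)&=\{(y,z')\,;\ z'\in Q(z,r),\ |y-\psi(z)|<2Mr\},\\
W(z,r)&=\{(y,z')\,;\ z'\in Q(z,r),\ r/4<\delta(y,z')<r\}.
\end{align*}
The matrix $A$ is real and measurable on $\Omega$, with $|A|\leq\Lambda$ and $A\xi\cdot\xi\geq\Lambda^{-1}|\xi|^2$. The adjoint of $L$ is $L^*=-\d_t-\dv A^T\nabla$.

A bounded function $g$ on $\E\times(0,\infty)$ satisfies the \emph{Carleson condition} when
\begin{equation}\label{defCM}
\int_0^R\int_{Q(z_0,R)}g(z,r)^2\,dz\,\frac{dr}r\leq CR^{n+1}\qquad\text{for } z_0\in\E \text{ and } R>0.
\end{equation}

\begin{definition}\label{defReg}
The graph of $\psi$ is regular, or parabolic uniformly rectifiable, when
\[
\beta(z,r):=\inf_{\ell\text{ affine}}\ \frac1r\Big(\fint_{Q(z,r)}|\psi-\ell|^2\Big)^{1/2}
\]
satisfies the Carleson condition.
\end{definition}

This is equivalent to asking that $D_t^{1/2}\psi$ lie in parabolic BMO \cite{H,HLN}, but we shall not use that fact.

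\begin{definition}\label{defDKP}
The matrix $A$ satisfies the weak DKP condition when
\[
\alpha(z,r):=\Big(\fint_{W(z,r)}\Big|A-\fint_{W(z,r)}A\Big|^2\Big)^{1/2}
\]
satisfies the Carleson condition.
\end{definition}

By Poincar\'e's inequality, this holds as soon as $|\nabla A|^2\delta+|\d_tA|^2\delta^3$ is the density of a Carleson measure on $\Omega$, and in particular under the assumptions of Theorem \ref{Known}.

\ms
We now recall some parabolic theory. Let $\omega^P$ be the parabolic measure of $L$ with pole $P\in\Omega$, which we view as a measure on $\E$ through $\Psi$. Let $G(P,\cdot)$ be the Green function, extended by $0$ outside of $\Omega$. It solves $L^*G(P,\cdot)=0$ in $\Omega\setminus\{P\}$. For $z=(x,t)$ we use the poles
\[
P(z,r)=(\psi(x,t+4r^2)+r,\ x,\ t+4r^2).
\]
The following facts are classical and need no smoothness of $A$. See \cite{Ny,FSY}, and also \cite{HL,AEN} for nonsymmetric coefficients.

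\begin{lemma}\label{Standard}
There is an exponent $\kappa=\kappa(n,M,\Lambda)\in(0,1)$ such that the following holds.
\begin{enumerate}[(i)]
\item Let $v\geq0$ be continuous on $B(z,2r)$, vanish outside of $\Omega$, and be a weak subsolution of $L^*$ in $\Omega\cap B(z,2r)$. Then for $0<s\leq r$,
\[
\iint_{B(z,r)}|\nabla v|^2\lesssim r^n\sup_{B(z,2r)}v^2
\qquad\text{and}\qquad
\sup_{B(z,s)}v\lesssim\Big(\frac sr\Big)^{\kappa}\sup_{B(z,r)}v.
\]
\item If $\varphi\in C_0^\infty(\R^{n+1})$ vanishes near $P$, then
\[
\int_\E\varphi\circ\Psi\,d\omega^P=-\iint_\Omega\big(G(P,\cdot)\,\d_t\varphi+A\nabla\varphi\cdot\nabla G(P,\cdot)\big).
\]
\item Let $P=P(z_0,R)$, $z\in Q(z_0,R)$, $r\leq R/C$, and $Q=Q(z,r)$. Then
\[
0<\omega^P(Q(z,2r))\lesssim\omega^P(Q),\qquad \sup_{B(z,r)}G(P,\cdot)\lesssim r^{-n}\omega^P(Q),
\]
and $\omega^{P(z,r)}(F)\approx\omega^P(F)/\omega^P(Q)$ for all Borel sets $F\subset Q$.
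\end{enumerate}
\end{lemma}

\begin{definition}\label{defAinfty}
The parabolic measure of $L$ is $A_\infty$ when there are $q>1$ and $C$ such that, for all $z_0$ and $R$, the measure $\omega^{P(z_0,R)}$ is absolutely continuous on $Q(z_0,R)$, and its density $f$ satisfies $(\fint_Qf^q)^{1/q}\leq C\fint_Qf$ for every ball $Q\subset Q(z_0,R)$. For $L^*$ we reverse time.
\end{definition}

It is more convenient to send the pole to infinity.

\begin{proposition}\label{Infinity}
There are a continuous function $u\geq0$ on $\R^{n+1}$, vanishing outside of $\Omega$ and with $\nabla u\in L^2_{loc}$, and a nonzero Radon measure $\mu$ on $\E$, such that
\begin{equation}\label{Riesz}
\int_\E\varphi\circ\Psi\,d\mu=-\iint_\Omega\big(u\,\d_t\varphi+A\nabla\varphi\cdot\nabla u\big)\qquad\text{for }\varphi\in C_0^\infty(\R^{n+1}),
\end{equation}
and such that for all $z\in\E$ and $r>0$,
\begin{equation}\label{doubling}
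\mu(Q(z,2r))\lesssim\mu(Q(z,r)),\qquad \sup_{B(z,r)}u\lesssim r^{-n}\mu(Q(z,r)),
\end{equation}
\begin{equation}\label{polechange}
\omega^{P(z,r)}\approx\frac{\mu}{\mu(Q(z,r))}\quad\text{on } Q(z,r).
\end{equation}
\end{proposition}

\bp
Let $P_i=P(0,i)$, and divide $G(P_i,\cdot)$ and $\omega^{P_i}$ by $\omega^{P_i}(Q(0,1))$. By Lemma \ref{Standard} and the interior H\"older estimate, on each compact set and for $i$ large, the measures are bounded, the functions are bounded and equicontinuous, and their gradients are bounded in $L^2$. Any subsequential limit has the stated properties.
\ep

By \eqref{polechange}, the parabolic measure of $L$ is $A_\infty$ exactly when $\mu$ is an $A_\infty$ weight on $\E$. In general, we denote by $k$ the density of the absolutely continuous part of $\mu$, and call it the Poisson kernel.

For a kernel $f$ on $\E$, we write $f_r(z)=r^{-n-1}f(x/r,t/r^2)$. We use the integrable weight
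\[
w(z)=(1+|x|^4+t^2)^{-(n+2)/4}\approx(1+\|z\|)^{-n-2}
\]
as a cut-off function. For $Q=Q(z_0,R)$ we set
\begin{align*}
\cE(Q)&=\int_\E\ln^+\Big(\frac{\mu(Q)}{|Q|\,k(z)}\Big)\,w_R(z-z_0)\,dz,\\
\cB(Q)&=\int_0^R\int_\E\beta(z,r)^2\,w_R(z-z_0)\,dz\,\frac{dr}r,
\end{align*}
and we define $\cA(Q)$ like $\cB(Q)$, with $\alpha$ in place of $\beta$. These numbers may be infinite. Here is the general form of our result.

\begin{theorem}\label{Main2}
Let $\Omega$ be the domain above a Lip$(1,1/2)$ graph, and let $A$ be any real, bounded, measurable, and elliptic matrix. There is a constant $C=C(n,M,\Lambda)$ such that for every ball $Q\subset\E$,
\[
\cB(Q)\leq C\big(1+\cE(Q)+\cA(Q)\big)
\qquad\text{and}\qquad
\cE(Q)\leq C\big(1+\cB(Q)+\cA(Q)\big).
\]
\end{theorem}

\noindent{\em Proof of Theorem \ref{Main1} from Theorem \ref{Main2}.}
Cover $\E$ by balls of radius $R$ with bounded overlap. Since $w$ is integrable, we see that the graph is regular if and only if $\sup_Q\cB(Q)<\infty$, and that the weak DKP condition means that $\sup_Q\cA(Q)<\infty$. By doubling, the logarithm of $\mu(Q(z,R))/\mu(Q(z_0,R))$ is $O(\ln(2+\|z-z_0\|/R))$. So the same covering shows that $\sup_Q\cE(Q)<\infty$ if and only if
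\begin{equation}\label{logk}
\sup_Q\fint_Q\ln^+\Big(\frac{\mu(Q)}{|Q|\,k}\Big)<\infty.
\end{equation}

If $\mu$ is an $A_\infty$ weight, then $|\{k<\lambda\mu(Q)/|Q|\}\cap Q|\leq C\lambda^c|Q|$ for some $c>0$, and \eqref{logk} follows. Conversely, \eqref{logk} implies that $k\geq c\mu(Q)/|Q|$ on three quarters of $Q$. Hence $\mu(F)\geq c\mu(Q)/4$ whenever $F\subset Q$ and $|F|\geq|Q|/2$. For a doubling measure, this is one of the classical characterizations of $A_\infty$ \cite{CF,ST}.

Thus (i) and (ii) are equivalent. Definitions \ref{defReg} and \ref{defDKP} are not affected by reversing time and transposing $A$, so (ii) and (iii) are equivalent as well.
\ep

\section{Proof of Theorem \ref{Main2}}\label{SProof}

We only use \eqref{Riesz}, \eqref{doubling}, and Lemma \ref{Standard}(i). These are invariant under translations, parabolic dilations, and multiplication of $(u,\mu)$ by a constant. So we may assume that $Q=Q(0,1)$ and $\mu(Q)=|Q|$. For the same reason, each time we prove a scale invariant estimate at a point $(z,r)$, we may assume that $(z,r)=(0,1)$ and $\psi(0)=0$.

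Set $h(z)=(1+\|z\|)^{-2n-5}$. For a function $g\geq0$ on $\E\times(0,\infty)$, and for $0<\rho<1$ and $\lambda>0$, define
\[
\|g\|_\rho^2=\int_\rho^1\int_\E g(z,r)^2w(z)\,dz\,\frac{dr}r,
\qquad
\av g_\lambda(z,r)^2=\big(h_{\max(\lambda,1)r}*g(\cdot,\lambda r)^2\big)(z).
\]
Note that $\|g\|_\rho$ is finite when $g$ is bounded. None of our constants will depend on $\rho$.

\begin{lemma}\label{Schur}
If $0\leq g\leq1$ and $\lambda>0$, then
\[
\|g(\cdot,\lambda\,\cdot)\|_\rho+\|\av g_\lambda\|_\rho\lesssim\|g\|_\rho+|\ln\lambda|^{1/2}.
\]
\end{lemma}

\bp
We have $w(z-z')\lesssim w(z)(1+\|z'\|)^{n+2}$, so $h_s*w\lesssim w$ for $s\leq1$. By Fubini's theorem, the radii $r\in(\rho,1)$ such that $\lambda r\in(\rho,1)$ contribute at most $C\|g\|_\rho^2$ to the squared norms. The other radii form a set of $dr/r$ measure at most $|\ln\lambda|$, on which we use $g\leq1$.
\ep

We shall often combine this with Minkowski's inequality. If a function is bounded by a sum or an integral of such averages of $g$, with coefficients that decay like a positive power of $\min(\lambda,1/\lambda)$, then its norm is at most $C(1+\|g\|_\rho)$.

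Next we introduce the substitute for $G/D$. Let $\Phi(z)=c\exp(-|x|^2/2-t^2/2)$, with $\int\Phi=1$, and set
\[
K(z,r)=\Phi_r*\mu(z),\qquad
E(z,r)^2=r^2|\nabla_x\ln K|^2+2r^4|\d_t\ln K|^2.
\]
Since $\mu$ is doubling, $K(z,r)\approx r^{-n-1}\mu(Q(z,r))$, the function $E$ is bounded, and there is an exponent $N_0$ such that
\begin{equation}\label{growth}
K(z',r')\lesssim\Big(\frac{r'+\|z-z'\|}r\Big)^{N_0}K(z,r)\qquad\text{for } r'\geq r.
\end{equation}
We set $H(z)=(1+\|z\|)^{-N}$, where $N$ is so large, depending on $n$ and $N_0$, that $H$ absorbs the polynomial factors that we meet below. In particular,
\[
H_r*\mu(z)\lesssim K(z,r)\qquad\text{and}\qquad H(z)K(z,1)\lesssim h(z)K(0,1).
\]
By \eqref{doubling} and Lemma \ref{Standard}(i),
\begin{equation}\label{ubound}
\sup_{B(z,r)}u\lesssim rK(z,r),\qquad \iint_{B(z,r)}|\nabla u|^2\lesssim r^{n+2}K(z,r)^2.
\end{equation}
Testing \eqref{Riesz} with a bump function gives $\mu(Q(z,s))\lesssim s^n\sup_{B(z,4s)}u$. So the H\"older estimate of Lemma \ref{Standard}(i) yields
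\begin{equation}\label{Holder}
K(z,s)\lesssim(s/r)^{\kappa-1}K(z,r)\qquad\text{for } s\leq r.
\end{equation}

The following lemma is the only place where the Poisson kernel appears.

\begin{lemma}\label{Log}
We have $\displaystyle 1+\cE(Q)\approx1+\sup_{0<\rho<1}\|E\|_\rho^2$.
\end{lemma}

\bp
The kernel $\Phi_r$ is a Gaussian with variance $r^2$ in each $x_i$ and $r^4$ in $t$. Hence
\begin{equation}\label{eqK}
r\d_rK=r^2\Delta_xK+2r^4\d_t^2K,
\end{equation}
and so $E^2=(r\d_r-r^2\Delta_x-2r^4\d_t^2)\ln K$. We multiply by $w$ and integrate by parts, which is legitimate because $\ln K(\cdot,r)$ grows at most logarithmically and has bounded derivatives. We get
\begin{align*}
\|E\|_\rho^2={}&\int w\ln K(\cdot,1)-\int w\ln K(\cdot,\rho)\\
&+\int_\rho^1\int\big(r^2\nabla_xw\cdot\nabla_x\ln K+2r^4\d_tw\,\d_t\ln K\big)\,dz\,\frac{dr}r.
\end{align*}
The first term is $O(1)$ by \eqref{growth}. So is the last one, since $|\nabla_xw|+|\d_tw|\lesssim w$ and $E\lesssim1$. Moreover,
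\[
\ln^+K(z,\rho)\leq\ln^+K(z,1)+\frac{K(z,\rho)}{K(z,1)},
\]
and the integral of $K(\cdot,\rho)$ over any ball $Q(z,1)$ is at most $CK(z,1)$. Thus $\int w\ln^+K(\cdot,\rho)\lesssim1$, and
\begin{equation}\label{logid}
\|E\|_\rho^2=\int w\,\ln^+\frac1{K(\cdot,\rho)}+O(1).
\end{equation}
The function $s\mapsto\ln^+(1/s)$ is convex and nonincreasing, and $K(\cdot,\rho)\geq\Phi_\rho*k$. By Jensen's inequality, the integral in \eqref{logid} is at most $\int(\Phi_\rho*w)\ln^+(1/k)\lesssim\cE(Q)$. For the other direction, $K(\cdot,\rho)$ tends to $k$ almost everywhere as $\rho\to0$, and we apply Fatou's lemma.
\ep

We also need a Littlewood--Paley decomposition. Let $S$ be a real even Schwartz function on $\E$ whose Fourier transform has compact support and equals $1$ near the origin. Put $\theta=S_{1/2}-S$, so that $\sum_{j\leq J}\theta_{2^j}*f=f-S_{2^J}*f$. Let $\wt\theta$ be an even Schwartz function whose Fourier transform has compact support away from the origin, and such that $\wt\theta*\theta=\theta$. Set
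\[
d(z,r)=\frac{|\theta_r*\psi(z)|}r,\qquad
b(z,r)^2=\inf_{\ell\text{ affine}}\ \frac1{r^2}\int|\psi-\ell|^2(z')\,h_r(z-z')\,dz'.
\]
Both functions are bounded. The next lemma is a form of Dorronsoro's theorem \cite{Do}.

\begin{lemma}\label{Dorr}
We have $\beta+d\lesssim b$ pointwise, and
\[
\|b\|_\rho\lesssim1+\|\beta\|_\rho,\qquad \|b\|_\rho\lesssim1+\|d\|_\rho.
\]
\end{lemma}

\bp
The pointwise bound is clear, because $\theta$ annihilates affine functions. Let $\ell_i$ be optimal in the definition of $\beta(0,2^i)$. Comparing consecutive $\ell_j$, we find that the $L^2$ average of $\psi-\ell_0$ on $Q(0,2^i)$ is at most $C2^i\sum_{0\leq j\leq i}\beta(0,2^j)$. Hence $b(0,1)\lesssim\sum_{j\geq0}2^{-j}\beta(0,2^j)$, and Lemma \ref{Schur} gives the first norm estimate.

For the second one it is enough to show that
\begin{equation}\label{bd}
b(0,1)\lesssim\sum_{j\in\mathbb Z}2^{-|j|}d_j,\qquad\text{where } d_j=\av d_{2^j}(0,1).
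\end{equation}
Let $\psi^{(j)}=\theta_{2^j}*\psi$. For $j\leq0$, the norm of $\psi^{(j)}$ in $L^2(h\,dz)$ is $2^jd_j$. For $j\geq1$, the identity $\psi^{(j)}=\wt\theta_{2^j}*\psi^{(j)}$ gives
\[
2^{-j}|\psi^{(j)}|+|\nabla_x\psi^{(j)}|+2^j|\nabla_x^2\psi^{(j)}|+2^j|\d_t\psi^{(j)}|\lesssim d_j\qquad\text{on } Q(0,2^j).
\]
So $R_j(z)=\psi^{(j)}(z)-\psi^{(j)}(0)-x\cdot\nabla_x\psi^{(j)}(0)$ is $O(2^{-j}\|z\|^2d_j)$ on $Q(0,2^j)$. Outside of this ball, $R_j(z)=O(2^jd(z,2^j)+\|z\|d_j)$ and $h\approx2^{-j(n+4)}h_{2^j}$. Since $\int\|z\|^4h<\infty$, the norm of $R_j$ in $L^2(h\,dz)$ is at most $C2^{-j}d_j$. Finally, $S_{2^J}*\psi$ differs from an affine function by $O(2^{-J}\|z\|^2)$. We add these estimates and let $J\to\infty$ to get \eqref{bd}.
\ep

\begin{proposition}\label{Main3}
For $0<\rho<1$,
\begin{equation}\label{first}
\|b\|_\rho\lesssim1+\|E\|_\rho+\|\alpha\|_\rho
\end{equation}
and
\begin{equation}\label{second}
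\|E\|_\rho\lesssim1+\|b\|_\rho+\|\alpha\|_\rho.
\end{equation}
\end{proposition}

\noindent{\em Proof of Theorem \ref{Main2} from Proposition \ref{Main3}.}
By Lemma \ref{Dorr}, we may replace $b$ by $\beta$ in \eqref{first} and \eqref{second}. We square these inequalities, take the supremum over $\rho$, and apply Lemma \ref{Log}.
\ep

\noindent{\em Proof of Proposition \ref{Main3}.}
There are six steps. In Steps 1 and 2 we replace $A$ by a constant matrix and $\mu$ by a multiple of Lebesgue measure in the identity \eqref{Riesz}. Step 3 builds the test functions. Step 4 shows that the graph is flat wherever the errors are small. Step 5 is the core of the proof and gives \eqref{first}. In Step 6 we prove \eqref{second}.

\ms
\noindent{\bf Step 1: Freezing the coefficients.}
Let $A_{z,r}$ be the average of $A$ on $B(z,r)\cap\Omega$, and set
\[
\gamma(z,r)^2=\fint_{B(z,r)\cap\Omega}|A-A_{z,r}|^2,\qquad
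\wt\gamma(z,r)=\sum_{j\geq0}2^{-j}\gamma(z,2^jr).
\]
As in \cite{DLM}, these numbers are controlled by $\alpha$:
\begin{equation}\label{gammaalpha}
\|\wt\gamma\|_\rho\lesssim1+\|\alpha\|_\rho.
\end{equation}
Indeed, let $r_j=3M2^{-j}r$, and let $\bar A$ be the average of $A$ on $W(z,r_0)$. Take $z'\in Q(z,r_0)$. Any two consecutive regions in the list $W(z,r_0)$, $W(z',r_0)$, $W(z',r_1),\dots$ share a fixed proportion of their measure. Hence
\[
\Big(\fint_{W(z',r_j)}|A-\bar A|^2\Big)^{1/2}\lesssim\alpha(z,r_0)+\sum_{i=0}^j\alpha(z',r_i).
\]
The set $B(z,r)\cap\Omega$ is covered by the layers $\{r_j/4<\delta<r_j\}$ that lie above $Q(z,r_0)$. By Fubini's theorem, the integral of $|A-\bar A|^2$ on the $j$-th layer is at most
\[
Cr_j\int_{Q(z,r_0)}\Big(\fint_{W(z',r_j)}|A-\bar A|^2\Big)\,dz'.
\]
Therefore $\gamma(z,r)\lesssim\alpha(z,r_0)+\sum_{i\geq0}2^{-i/2}\av\alpha_{2^{-i}}(z,r_0)$, and \eqref{gammaalpha} follows from Lemma \ref{Schur}.

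Now work at $(0,1)$. Set $A_0=A_{0,1}$ and $L_0=\d_t-\dv A_0\nabla$. For a Schwartz function $\varphi$ on $\R^{n+1}$, let
\[
[\varphi]=\sup_Y\,(1+|Y|)^N\big(|\varphi|+|\nabla\varphi|+|\d_t\varphi|\big).
\]
By \eqref{growth} and \eqref{ubound}, the identity \eqref{Riesz} remains valid for such $\varphi$, and it can be written as
\[
\int\varphi\circ\Psi\,d\mu+\iint u\,L_0\varphi=-\iint_\Omega(A-A_0)\nabla\varphi\cdot\nabla u.
\]
On $B(0,2^j)\cap\Omega$, the $L^2$ norm of $A-A_0$ is at most $C2^{Cj}\gamma(0,2^j)$, and that of $\nabla u$ is at most $C2^{Cj}K(0,1)$. Here the exponents depend only on $n$ and $N_0$. We apply the Cauchy--Schwarz inequality on dyadic annuli and obtain, since $N$ is large,
\begin{equation}\label{frozen}
\Big|\int\varphi\circ\Psi\,d\mu+\iint u\,L_0\varphi\Big|\lesssim[\varphi]\,K(0,1)\,\wt\gamma(0,1).
\end{equation}

\ms
\noindent{\bf Step 2: Replacing $\mu$ by Lebesgue measure.}
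Set
\[
\wt E=\av E_1+\int_0^1\lambda^\kappa\av E_\lambda\,\frac{d\lambda}\lambda,
\qquad
k_0=\fint_{Q(0,1)}K(\cdot,1)\approx K(0,1).
\]
Let $f$ be a function on $\E$ such that $|f|\leq H$, and $|f(z)-f(z')|\leq\|z-z'\|H(z)$ for $\|z-z'\|\leq1$. We claim that
\begin{equation}\label{pairing}
\Big|\int f\,d\mu-k_0\int f\,dz\Big|\lesssim k_0\,\wt E(0,1).
\end{equation}

Write $\Phi=\wt\Phi*\Phi_{1/2}$, where $\wt\Phi$ is another Gaussian. Then $K(\cdot,s)=\wt\Phi_s*K(\cdot,s/2)$, and \eqref{eqK} gives
\[
\int f\,\d_sK(\cdot,s)=-\int\Big(s\,\nabla_x(\wt\Phi_s*f)\cdot\nabla_xK(\cdot,s/2)+2s^3\,\d_t(\wt\Phi_s*f)\,\d_tK(\cdot,s/2)\Big).
\]
The derivatives of $\wt\Phi$ have integral $0$, so $|\nabla_x(\wt\Phi_s*f)|+s|\d_t(\wt\Phi_s*f)|\lesssim H$ for $s\leq1$. With \eqref{Holder}, we get
\[
\Big|\int f\,\d_sK(\cdot,s)\Big|\lesssim\int H\,E(\cdot,s/2)\,K(\cdot,s/2)\lesssim s^{\kappa-1}k_0\,\av E_{s/2}(0,1).
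\]
We integrate this over $0<s<1$, and find that $\int f\,d\mu$ differs from $\int fK(\cdot,1)$ by at most $Ck_0\wt E(0,1)$. In addition, Poincar\'e's inequality on the convex sets $Q(0,2^j)$ gives
\[
\int H\,|K(\cdot,1)-k_0|\lesssim\sum_{j\geq0}2^{(C-N)j}\int_{Q(0,2^j)}E(\cdot,1)K(\cdot,1)\lesssim k_0\av E_1(0,1).
\]
This proves \eqref{pairing}.

The function $\varphi\circ\Psi$ satisfies the assumptions on $f$, up to a factor $C[\varphi]$. So if we set $\varepsilon=\wt E+\wt\gamma$, then \eqref{frozen} and \eqref{pairing} imply that
\begin{equation}\label{test}
\Big|\int\varphi\circ\Psi\,dz+\frac1{k_0}\iint u\,L_0\varphi\Big|\lesssim[\varphi]\,\varepsilon(0,1).
\end{equation}
By Lemma \ref{Schur} and \eqref{gammaalpha},
\begin{equation}\label{epsnorm}
\|\varepsilon\|_\rho\lesssim1+\|E\|_\rho+\|\alpha\|_\rho.
\end{equation}

\ms
\noindent{\bf Step 3: Explicit solutions of the frozen equation.}
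Let $\ell$ be optimal in the definition of $b(0,1)$, and set $g=\psi-\ell$. Since $\psi$ is bounded in $L^2(h\,dz)$, so is $\ell$, and hence $|\ell(0)|+|\nabla_x\ell|\lesssim1$. The change of variables $y\mapsto y-\ell(x)$ transforms $L_0$ into
\[
L_1=\d_t-a\,\d_y^2-2\,p\cdot\nabla_x\d_y-\dv_x\Sigma\,\nabla_x,
\]
where the symmetric matrix $\left(\begin{smallmatrix}a&p^T\\p&\Sigma\end{smallmatrix}\right)$ is constant and uniformly elliptic. The function $\exp(i\xi\cdot x+i\tau t-\zeta y)$ solves $L_1v=0$ when
\[
\zeta=\zeta(\xi,\tau)=\frac1a\Big(i\,p\cdot\xi+\sqrt{a\,\Sigma\xi\cdot\xi-(p\cdot\xi)^2+ia\tau}\,\Big),
\]
with the principal square root. By ellipticity, $a\,\Sigma\xi\cdot\xi-(p\cdot\xi)^2\gtrsim|\xi|^2$. So on the support of $\widehat\theta$, the function $\zeta$ is smooth with uniform bounds, and $\operatorname{Re}\zeta\gtrsim1$.

Let $v^0(y,\cdot)$ and $v^1(y,\cdot)$ be the functions whose Fourier transforms are $\exp(-\zeta y)\widehat\theta$ and $-\zeta^{-1}\exp(-\zeta y)\widehat\theta$. They solve $L_1v=0$ on $\R^{n+1}$, and
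\begin{equation}\label{traces}
v^0(0,\cdot)=\theta,\qquad \d_yv^1(0,\cdot)=\theta,\qquad \int_\E v^1(0,z)\,dz=0.
\end{equation}
Pick a smooth function $\chi(y)$ equal to $1$ for $y\geq-1$ and to $0$ for $y\leq-2$. The functions $\chi v^0$ and $\chi v^1$ lie in a bounded subset of the Schwartz class, and so do our test functions
\[
\varphi^i(y,z)=(\chi v^i)(y-\ell(x),z),\qquad i=0,1.
\]

Now $L_0\varphi^i$ is supported where $-2\leq y-\ell(x)\leq-1$, while $u$ vanishes unless $y>\psi(z)$. So $u\,L_0\varphi^i$ vanishes unless $g(z)<-1$. By \eqref{growth} and \eqref{ubound},
\begin{equation}\label{exact}
\Big|\iint u\,L_0\varphi^i\Big|\lesssim K(0,1)\int_{\{g<-1\}}h\leq K(0,1)\,b(0,1)^2.
\end{equation}
By Taylor's formula and \eqref{traces},
\[
\varphi^1\circ\Psi(z)=(\chi v^1)(g(z),z)=v^1(0,z)+g(z)\theta(z)+O\big(g(z)^2h(z)\big).
\]
The first term has integral $0$, and $\int g\theta=\theta*\psi(0)$. We insert this and \eqref{exact} in \eqref{test}, and conclude that
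\begin{equation}\label{linear}
d\lesssim\varepsilon+b^2\qquad\text{on }\E\times(0,\infty).
\end{equation}

\ms
\noindent{\bf Step 4: Small errors imply flatness.}
In the space variables, flatness at most scales is automatic. Set
\[
\nu_0(z,r)^2=\frac1{r^2}\fint_{|x'|<r}|\psi(x+x',t)+\psi(x-x',t)-2\psi(x,t)|^2\,dx',
\]
with $\nu_0=0$ if $n=1$, and let $\nu=\av{\nu_0}_1$. Plancherel's theorem, applied for each $t$ to a localization of the Lipschitz function $\psi(\cdot,t)$, shows that $\nu_0$ satisfies \eqref{defCM}. Hence $\|\nu\|_\rho\lesssim1$.

We claim that for each $\eta>0$ there is $c_0=c_0(\eta,n,M,\Lambda)>0$ such that
\begin{equation}\label{weak}
\varepsilon(z,r)+\nu(z,r)\leq c_0\quad\Longrightarrow\quad b(z,r)\leq\eta.
\end{equation}
Suppose not. Then there are $\psi_i$, $A_i$, $u_i$, $\mu_i$, normalized by $\psi_i(0)=0$ and $k_0=1$, for which $\varepsilon(0,1)+\nu(0,1)$ tends to $0$ while $b(0,1)>\eta$. Along a subsequence, $\psi_i$ converges locally uniformly, the frozen matrices converge, and by \eqref{ubound} the $u_i$ converge weakly-$*$ in $L^\infty$ on each compact set. We denote the limits by $\psi$, $A_0$, and $u$, and define $\Omega$, $\delta$, $\Psi$, and $L_0$ accordingly.

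By \eqref{pairing}, $\mu_i$ converges weakly to Lebesgue measure. So \eqref{doubling} shows that $0\leq u\lesssim\delta$ in $\Omega$, and of course $u=0$ outside of $\Omega$. By \eqref{test},
\begin{equation}\label{limit}
\iint u\,L_0\varphi=-\int\varphi\circ\Psi\,dz\qquad\text{for }\varphi\in C_0^\infty(\R^{n+1}).
\end{equation}
In particular $L_0^*u=0$ in $\Omega$. Thus $u$ is smooth in $\Omega$, with $|\d_tu|\lesssim1/\delta$, and is continuous on $\R^{n+1}$. Also, the second differences of $\psi$ in $x$ vanish for $|x'|<1$, so $\psi(\cdot,t)$ is affine for each $t$.

Let us show that $\psi$ does not depend on $t$. Set
\[
U(y,z)=\int_{-\infty}^yu(y',z)\,dy'.
\]
This function is continuous, nonnegative, and zero outside of $\Omega$. Given $f\in C_0^\infty(\R^{n+1})$, we apply \eqref{limit} to $\varphi(y,z)=\int_y^\infty f(y',z)\,dy'$, cut off far below the graph. After an integration by parts in $y$ we get $\iint U\,L_0f=-\iint_\Omega f$, that is,
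\begin{equation}\label{obstacle}
L_0^*U=-\1_\Omega.
\end{equation}

Fix $s>0$. Let $U^s(y,x,t)=U(y,x,t+s)$, let $\Omega^s$ be the corresponding translate of $\Omega$, and put $V=U^s-U$. The difference $u(y,x,t+s)-u(y,x,t)$ vanishes when $\delta\leq-M\sqrt s$. It is $O(\sqrt s)$ when $|\delta|\leq2M\sqrt s$, and $O(s/\delta)$ when $\delta\geq2M\sqrt s$. We integrate in $y$ and find that
\begin{equation}\label{loggrowth}
|V|\lesssim s\,\ln\big(2+|\delta|/\sqrt s\big).
\end{equation}
By \eqref{obstacle}, $L_0^*V=\1_\Omega-\1_{\Omega^s}$ is bounded, so $\d_tV$ and $\nabla^2V$ lie in $L^2_{loc}$. At a point where $V>0$ we have $U^s>0$, so the point lies in $\Omega^s$. Hence $L_0^*V\leq0$ almost everywhere on $\{V>0\}$. It follows that $V^+$ is a subsolution of $L_0^*$, and it vanishes outside of $\Omega^s$. We apply the H\"older estimate of Lemma \ref{Standard}(i) in $\Omega^s$. By \eqref{loggrowth}, on any fixed compact set $V^+$ is $O(R^{-\kappa}\ln R)$ as $R\to\infty$. Thus $V^+=0$. The same argument, in $\Omega$, gives $V^-=0$.

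So $U$ is independent of $t$, and by \eqref{obstacle} the same is true of $\psi$. Therefore $\psi$ is affine. By dominated convergence, the numbers $b(0,1)$ associated to $\psi_i$ tend to $0$. This contradiction proves \eqref{weak}.

\ms
\noindent{\bf Step 5: The absorption argument.}
Since $b$ is bounded, \eqref{weak} implies that $b^2\leq\eta b+C_\eta(\varepsilon+\nu)$ everywhere. By Lemma \ref{Dorr} and \eqref{linear},
\begin{align*}
\|b\|_\rho&\leq C\big(1+\|d\|_\rho\big)\leq C\big(1+\|\varepsilon\|_\rho+\|b^2\|_\rho\big)\\
&\leq C\eta\,\|b\|_\rho+C_\eta\big(1+\|\varepsilon\|_\rho\big),
\end{align*}
where $C$ does not depend on $\eta$. We choose $\eta=1/(2C)$. The norm $\|b\|_\rho$ is finite, so the first term can be absorbed, and \eqref{first} follows from \eqref{epsnorm}.

\ms
\noindent{\bf Step 6: Proof of the reverse estimate.}
We start with the bounded function $m(z,r)=|\theta_r*\mu(z)|/K(z,r)$. By \eqref{traces}, $|\varphi^0\circ\Psi-\theta|\lesssim|g|H$. So \eqref{frozen} and \eqref{exact} give
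\[
|\theta*\mu(0)|\lesssim K(0,1)\,(\wt\gamma+b^2)(0,1)+\int|g|H\,d\mu.
\]
Decompose $g=S*g+\sum_{j\leq0}\psi^{(j)}$, where $\psi^{(j)}=\theta_{2^j}*\psi=\wt\theta_{2^j}*\psi^{(j)}$. For $j\leq0$ we have $|\wt\theta_{2^j}|*(H\mu)\lesssim H\,K(\cdot,2^j)$. With \eqref{Holder}, this yields
\[
\int|\psi^{(j)}|H\,d\mu\lesssim\int|\psi^{(j)}|\,H\,K(\cdot,2^j)\,dz\lesssim2^{\kappa j}K(0,1)\av d_{2^j}(0,1).
\]
In the same way, $\int|S*g|H\,d\mu\lesssim K(0,1)b(0,1)$. Since $d\lesssim b\lesssim1$, we obtain
\[
m\lesssim\wt\gamma+b+\sum_{j\leq0}2^{\kappa j}\av b_{2^j},
\]
and then, by Lemma \ref{Schur} and \eqref{gammaalpha},
\begin{equation}\label{mnorm}
\|m\|_\rho\lesssim1+\|b\|_\rho+\|\alpha\|_\rho.
\end{equation}

To go from $m$ to $E$, we need to control the growth of $K$. We claim that there is $c_1>0$ such that
\begin{equation}\label{slow}
b(z,r)+\wt\gamma(z,r)\leq c_1\quad\Longrightarrow\quad K(z,2r)\leq\sqrt2\,K(z,r).
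\end{equation}
Otherwise we take a limit of counterexamples, as in Step 4, now normalized by $K(0,1)=1$. The limiting function $\psi$ is affine. The measures converge weakly to some $\mu$, and since \eqref{growth} holds uniformly, $K(0,1)=1$ and $K(0,2)\geq\sqrt2$ for this limit. By \eqref{frozen}, the limit $u$ satisfies $\iint u\,L_0\varphi=-\int\varphi\circ\Psi\,d\mu$. Thus $u$ is a nonnegative solution of $L_0^*u=0$ in a half-space. It has polynomial growth, and it tends to $0$ at the boundary by Lemma \ref{Standard}(i).

After an affine change of the space variables, a time reversal, and an odd reflection, $u$ becomes an entire solution of the heat equation with polynomial growth, hence a polynomial. It is not zero, because $\mu\neq0$. Its parabolically homogeneous part $u_*$ of highest degree is caloric and odd in $y$, and $yu_*\geq0$. If $\Gamma$ denotes the heat kernel at time $1$, then
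\[
\d_yu_*(0)=\frac12\int_{\R^n}y\,u_*(y,x,-1)\,\Gamma(y,x)\,dy\,dx>0.
\]
So $u_*$ has degree $1$, and $u$ is a multiple of $y$. In the original variables, $u$ is a multiple of $\delta^+$. Then $\mu$ is a multiple of Lebesgue measure and $K$ is constant, a contradiction. This proves \eqref{slow}.

Now let $\Theta$ be one of the kernels $\d_{x_i}\Phi$ or $\d_t\Phi$, so that $E(0,1)K(0,1)$ is comparable to the largest of the numbers $|\Theta*\mu(0)|$. For $J\geq0$,
\[
\Theta*\mu=\sum_{j\leq J}(\Theta*\wt\theta_{2^j})*(\theta_{2^j}*\mu)+(\Theta*S_{2^J})*\mu.
\]
Since $\Theta$ is a derivative, $|\Theta*\wt\theta_{2^j}|+|\Theta*S_{2^j}|\lesssim2^{-j}H_{2^j}$ for $j\geq0$. Since the moments of $\wt\theta$ vanish, $|\Theta*\wt\theta_{2^j}|\lesssim4^jH$ for $j<0$. We use \eqref{growth} and \eqref{Holder}, and get that at the point $(0,1)$,
\[
E\lesssim\sum_{j<0}2^j\av m_{2^j}+\sum_{j=0}^J2^{-j}\frac{K(0,2^j)}{K(0,1)}\av m_{2^j}+2^{-J}\frac{K(0,2^J)}{K(0,1)}.
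\]
Take for $J$ the first integer $j\geq0$ such that $(b+\wt\gamma)(0,2^j)>c_1$, or let $J\to\infty$ if there is none. By \eqref{slow}, $K(0,2^j)\leq2^{j/2}K(0,1)$ for $0\leq j\leq J$. In both cases we obtain, after rescaling,
\[
E(z,r)\lesssim\sum_{j\in\mathbb Z}2^{-|j|/2}\av m_{2^j}(z,r)+\frac1{c_1}\sum_{j\geq0}2^{-j/2}(b+\wt\gamma)(z,2^jr).
\]
Then \eqref{second} follows from Lemma \ref{Schur}, \eqref{gammaalpha}, and \eqref{mnorm}. This completes the proof of Proposition \ref{Main3}, and with it the proofs of Theorems \ref{Main2} and \ref{Main1}.
\ep

\end{document}
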